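\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Bn}{B\langle n\rangle}
\newcommand{\BPn}{BP\langle n\rangle}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exs}[equation]{Examples}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}

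\title[The rate of redshift]{Algebraic K-theory of Postnikov truncations and the rate of redshift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rate at which chromatic redshift emerges along the Postnikov tower. Let $n\ge 1$ and let $R$ be any connective $E_\infty$ ring spectrum with $K(n)_*R\neq 0$. We show that the order of nilpotence of $v_{n+1}$ on the connective Morava K-theory of $\K(\tau_{<m}R)$ is $m^{1+1/n}$, up to constants that do not depend on $R$. Along the way, we improve Waldhausen's linear connectivity estimate to an optimal superlinear estimate mod $v_{n+1}$-torsion, and we prove an effective form of Mitchell's vanishing theorem. For example, if $F$ is a finite spectrum of type $n+1$ and $m$ is large, then $F_d\K(\BPn)\to F_d\K(\tau_{<m}\BPn)$ is injective for $d\le cm^{1+1/n}$ and zero for $d\ge Cm^{1+1/n}$.
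\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The redshift program of Ausoni--Rognes \cite{AR} predicts that the algebraic K-theory of a ring spectrum of height $n$ is $v_{n+1}$-periodic. This prediction is now a theorem for the truncated Brown--Peterson spectra $\BPn$, by Hahn--Wilson \cite{HW}, and for all $E_\infty$ ring spectra, by Yuan \cite{Yuan} and Burklund--Schlank--Yuan \cite{BSY}. One would also like to know how the new periodic classes arise. The wish for a more explicit picture motivated the computations of topological Hochschild homology of $\BPn$ by Angelini-Knoll--Culver--H\"oning \cite{AKCH}, and the syntomic cohomology of $\BPn$ mod $(p,v_1,\dots,v_n)$ has since been computed by Angelini-Knoll \cite{AK}.

Redshift is invisible at each finite stage of the Postnikov tower. If $R$ is a connective ring spectrum, then $\K(R)$ is the limit of the spectra $\K(\tau_{<m}R)$. Every one of these is $K(n+1)$-acyclic for $n\ge 1$, by Mitchell \cite{Mit} when $m=1$ and by Land--Mathew--Meier--Tamme \cite{LMMT} in general. Thus $v_{n+1}$ is nilpotent at every stage, and redshift occurs because its order of nilpotence tends to infinity. The purpose of this paper is to determine how fast it does so.

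At height zero the corresponding problem concerns the rings $\Z/p^m$, and it has been solved. Antieau--Krause--Nikolaus \cite{AKN} show that $v_1$ has order of nilpotence $(p^m-1)/(p-1)$ in the mod $p$ syntomic cohomology of $\Z/p^m$, and Krause--Senger \cite{KS} determine the order in mod $p$ K-theory for $p\ge 5$. Hahn--Levy--Senger \cite{HLS} prove a crystallinity theorem in the opposite direction. They point out that the two results together make the $v_1$-adic and $p$-adic filtrations commensurate, which they regard as a quantitative form of redshift.

Much less is known at positive heights. Waldhausen's connectivity estimate \cite{Wal} shows that the order of nilpotence grows at least linearly in $m$. The crystallinity theorem of \cite{HLS} has a version at all heights, in which the required powers of $v_1,\dots,v_n$ again grow linearly with the range of degrees. The vanishing theorems of \cite{Mit,LMMT,CMNN} are qualitative, as is the continuity theorem of Ben-Moshe \cite{BM} for quotients by powers of $p,\dots,v_{n-1}$.

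For a ring spectrum $A$, write
\[ \ord_{n+1}(A)=\min\{N\ge 0 : v_{n+1}^N\cdot 1=0 \text{ in } k(n+1)_*\K(A)\}. \]
Our main result says that a single power law governs all $E_\infty$ ring spectra of height at least $n$.

\begin{thm*}[Theorem \ref{thm:rate}]
Let $n\ge1$ and let $R$ be a connective $E_\infty$ ring spectrum with $K(n)_*R\ne0$, or an $E_3$ form of $\BPn$. Then for all $m\ge 1$
\[ \frac{m^{1+1/n}}{384\,p^{n+3}}\;<\;\ord_{n+1}(\tau_{<m}R)\;\le\; 8p^4\,m^{1+1/n}+\ord_{n+1}(\Z). \]
\end{thm*}

The number $\ord_{n+1}(\Z)$ is finite by \cite{Mit}. In particular, the order of $v_2$ grows like $m^2$ for $ku$, and the order of $v_3$ grows like $m^{3/2}$ for $\mathrm{tmf}$. For the sphere spectrum the theorem applies at all heights at once.

The two inequalities come from two more general results, which we combine into a third. First, we extend Waldhausen's estimate. Let $\K(A,m)$ denote the fiber of $\K(A)\to\K(\tau_{<m}A)$. It is $(m+1)$-connective, and in general no better. Mod $v_{n+1}$-torsion, it vanishes in a much larger range.

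\begin{thm*}[Theorem \ref{thm:range}]
Let $R$ be a connective $E_2$ ring spectrum such that $v_{n+1}^r=0$ in $k(n+1)_*R$, where $r\ge1$, and let $A$ be a connective $E_1$ $R$-algebra. Then every class in $k(n+1)_d\K(A,m)$ is $v_{n+1}$-torsion for
\[ d\le \frac{m^{1+1/n}}{192\,p^2\,r^{1/n}}. \]
\end{thm*}

In particular, this holds with $r=1$ for all connective algebras over $\BPn$.

Second, we prove a vanishing theorem with explicit bounds.

\begin{thm*}[Theorem \ref{thm:vanishing}]
Let $R$ be a connective $E_2$ ring spectrum such that $v_{n+1}^m$ lies in the ideal $(p,v_1,\dots,v_{n-1})$ of $\MU_*R$. Then $k(n+1)_*\TC(R)$ is annihilated by $v_{n+1}^N$ for some $N\le 8p^4m^{1+1/n}$.
\end{thm*}

The hypothesis holds when $R=\tau_{<m}R$. It also holds when $R$ receives an $E_2$ map from $\BPn$ that kills $v_n^m$, which is the direct analogue of $\Z/p^m$. The proof does not use the earlier vanishing theorems.

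Finally, for truncated Brown--Peterson spectra we pass from Morava K-theory to homotopy groups, where the power law becomes a threshold.

\begin{thm*}[Theorem \ref{thm:threshold}]
Let $\Bn$ be an $E_3$ form of $\BPn$ and let $F$ be a finite $p$-local spectrum of type $n+1$. There are constants $c,C>0$ such that, for all large $m$, the map
\[ F_d\K(\Bn)\longrightarrow F_d\K(\tau_{<m}\Bn) \]
is injective for $d\le cm^{1+1/n}$ and zero for $d\ge Cm^{1+1/n}$.
\end{thm*}

For example, at $p\ge5$ the groups $V(1)_*\K(\ell)$ embed in $V(1)_*\K(\tau_{<m}\ell)$ through a range of degrees that is quadratic in $m$.

We now describe the proofs. Both come down to comparing the numbers $qm$ and $q^{n+1}$, which balance when $q=m^{1/n}$. For the stable range, we filter $\THH(A)$ by the Whitehead tower of $A$ run at speed $m$. The part of weight at least $q$ is $qm$-connective, and the circle action forces the lower weights to be killed by a power of $v_{n+1}$ of size about $q^{n+1}$. Filtrations of this kind go back to Brun \cite{Brun} and Angelini-Knoll--Salch \cite{AKS}, and the use of weights in the circle action goes back to Hesselholt--Madsen \cite{HM}. For the vanishing theorem, we take the $C_q$-norm of the given relation in $\MU_*R$ and map it to $\THH(R)^{hC_q}$. One side becomes $v_{n+1}^{qm}$, and the other becomes divisible by a power of $v_{n+1}$ of size about $q^{n+1}$. This is in the tradition of the nilpotence arguments with power operations in \cite{MNN,Hahn}, with $\THH(R)$ standing in for a commutative multiplication on $R$.

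The qualitative redshift theorems are an input to the lower bound in Theorem \ref{thm:rate}, and we do not reprove them. We have not optimized the constants. We prove the upper bound in homotopy, as opposed to Morava K-theory, only over $\Bn$; see Question \ref{question}.

\subsubsection*{Conventions}
We fix a prime $p$ and an integer $n\ge1$, and we put $h=n+1$. We write $\K(A)$ for connective algebraic K-theory, $K(h)$ and $k(h)$ for Morava K-theory and its connective cover, and $\TC$ for $p$-complete topological cyclic homology. The spectrum $\MU$ is localized at $p$, and $F_*X=\pi_*(F\wedge X)$. The circle group is $\T$, and all actions are Borel actions. Coefficient spectra carry the trivial action. A class is $f$-torsion if some power of $f$ annihilates it. The largest power of $p$ dividing $w$ is denoted $w_p$, and $\doteq$ denotes equality up to a unit.

As in \cite{AKCH}, an $E_3$ form $\Bn$ of $\BPn$ is a $p$-local complex oriented $E_3$ ring spectrum for which the orientation induces an isomorphism $\Z_{(p)}[v_1,\dots,v_n]\cong\pi_*\Bn$. Such forms exist for all $p$ and $n$ by \cite{HW}.

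\section{Topological cyclic homology with $k(n+1)$ coefficients}

In this section we collect some elementary facts about circle actions on $k(h)$-modules. We then recall what we need from trace methods.

\subsection{Circle actions}
Let $v_i\in\MU_{2p^i-2}$ be the coefficient of $z^{p^i}$ in the $p$-series $[p](z)$, so that $v_0=p$, and let $I_j=(v_0,\dots,v_{j-1})$. Mod $I_j$, the $p$-series begins with $v_jz^{p^j}$. Strictly isomorphic formal group laws over a ring determine the same ideal $I_j$ and the same class of $v_j$ mod $I_j$ (see \cite[Appendix A2]{Rav}).

We regard $k(h)$ as an $E_1$ $\MU$-algebra, using \cite[\S3]{Ang}, with
\[ \pi_*k(h)=\F_p[v],\qquad v=v_h,\qquad [p](z)=vz^{p^h}. \]
Then $\pi_*k(h)^{h\T}$ is the graded power series ring $\F_p[v][[t]]$ with $|t|=-2$. For $w\ge1$ we have
\begin{equation}\label{eq:wseries}
[w](t)\doteq v^{a(w)}t^{w_p^h},\qquad a(w)=\frac{w_p^h-1}{p^h-1},
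\end{equation}
with equality if $w$ is a power of $p$.

Let $X$ be an $\MU$-module with $\T$-action. Since $\T/C_w$ is the unit circle in a character with Euler class $[w](t)$, there is a Gysin cofiber sequence
\begin{equation}\label{eq:gysin}
\Sigma^{-2}X^{h\T}\xrightarrow{\ [w](t)\ }X^{h\T}\longrightarrow X^{hC_w}.
\end{equation}
In particular, $\pi_*k(h)^{hC_w}=\F_p[v][[t]]/([w](t))$.

\begin{lem}\label{lem:nakayama}
Let $Y$ be a connective $E_1$ ring spectrum with an action of a closed subgroup $G$ of $\T$, and let $X=k(h)\wedge Y$. If $v^N$ is divisible by $v^{N+1}$ in $\pi_*X^{hG}$, then $v^N=0$ in $\pi_*X^{hG}$.
\end{lem}

\begin{proof}
Write $v^N(1-vy)=0$. The class $y$ has negative degree, so it maps to zero in $\pi_*X$. Multiplication by $1-vy$ is therefore an equivariant self-map of $X$ that is an underlying equivalence. Hence it induces an equivalence of $X^{hG}$.
\end{proof}

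\begin{lem}\label{lem:finitegroups}
Let $R$ be an $E_2$ ring spectrum with $v^r=0$ in $k(h)_*R$, where $r\ge1$. Then $v^{2rq^h}=0$ in $\pi_*(k(h)\wedge\THH(R))^{hC_q}$ for every power $q\ge 1$ of $p$.
\end{lem}

\begin{proof}
Let $X=k(h)\wedge\THH(R)$. The class $v^r$ vanishes in $\pi_*X$, so it is divisible by $t$ in $\pi_*X^{h\T}$ by \eqref{eq:gysin} for $w=1$. The classes $v$ and $t$ are central. Hence $v^{a(q)+rq^h}$ is divisible by $v^{a(q)}t^{q^h}=[q](t)$, and it maps to zero in $\pi_*X^{hC_q}$. Finally, $a(q)\le rq^h$.
\end{proof}

\begin{lem}\label{lem:oriented}
Let $R$ be a $p$-local complex oriented $E_2$ ring spectrum such that $v_h\in I_h\pi_*R$.
\begin{enumerate}
\item We have $v=0$ in $k(h)_*R$.
\item If $v_n^m\in I_n\pi_*R$, then $v_h^m\in I_n\MU_*R$.
\end{enumerate}
\end{lem}

\begin{proof}
The formal group laws over $\MU_*R$ coming from $\MU$ and from $R$ are strictly isomorphic. So the assumed relations hold in $\MU_*R$ for the classes $v_i$ coming from $\MU$. The first part follows because $I_h$ maps to zero in $k(h)_*R$. The second follows because $v_h$ is a multiple of $v_n$ mod $I_n$.
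\end{proof}

\begin{exs}\label{exs}
The lemma applies to $\Bn$, where $I_h$ contains all classes of positive degree, and therefore to any $E_2$ ring spectrum under $\Bn$. It also applies to the connective cover of a Lubin--Tate theory of height $n$. There, every class of degree at least $|v_n|$ is a multiple of $v_n$.
\end{exs}

\subsection{Trace methods}
If $Y$ is a $j$-connective cyclotomic spectrum, then $\TC(Y)$ is $(j-1)$-connective. Moreover, $\TC/p$ preserves colimits of connective cyclotomic spectra. Both facts are in \cite[\S2]{CMM}. Let $M$ be a connective spectrum annihilated by a power of $p$. It follows that $M\wedge\TC(Y)\simeq\TC(M\wedge Y)$ for connective $Y$, where $M$ has the trivial cyclotomic structure. The formula of Nikolaus--Scholze \cite[Corollary 1.5]{NS} then gives a fiber sequence
\begin{equation}\label{eq:NS}
M\wedge\TC(Y)\longrightarrow (M\wedge Y)^{h\T}\xrightarrow{\ \varphi-\mathrm{can}\ }(M\wedge Y)^{t\T},
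\end{equation}
which is natural in $M$ and $Y$.

We also use the theorem of Dundas--Goodwillie--McCarthy \cite{DGM}. For a connective $E_1$ ring spectrum $A$, it says that $A\to\pi_0A$ induces a $p$-adic equivalence on the fiber of the trace map $\K\to\TC$.

\section{Relative algebraic K-theory mod $v_{n+1}$-torsion}

Throughout this section, $R$ is a connective $E_2$ ring spectrum, $A$ is a connective $E_1$ $R$-algebra, and $m\ge1$. We first filter the relative term $\K(A,m)$. We then bound the torsion in each layer.

\subsection{The Whitehead filtration}
The functor sending a connective spectrum $X$ to the filtered spectrum $w\mapsto\tau_{\ge wm}X$ is lax symmetric monoidal. Apply it to $A$ and take topological Hochschild homology in filtered spectra. We obtain a tower of spectra with $\T$-action
\[ \cdots\longrightarrow Y^2\longrightarrow Y^1\longrightarrow Y^0=\THH(A). \]
It has the following properties.
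\begin{enumerate}
\item The spectrum $Y^w$ is $wm$-connective. Indeed, this condition on a filtered spectrum is preserved by Day convolution and by colimits.
\item It is a tower of $\THH(R)$-modules in spectra with $\T$-action, because $\THH$ is symmetric monoidal.
\item The layer $\gr^wY=Y^w/Y^{w+1}$ is the weight $w$ part of $\THH$ of the associated graded ring spectrum $\gr A$.
\item There are compatible Frobenius maps $Y^w\to(Y^{pw})^{tC_p}$ by \cite[Appendix A]{AMMN}. Composing with the maps induced by $Y^{pw}\to Y^w$ gives a tower of cyclotomic spectra.
\end{enumerate}
By naturality with respect to $A\to\tau_{<m}A$, the map $Y^0\to\gr^0Y$ of cyclotomic spectra is $\THH(A)\to\THH(\tau_{<m}A)$. Consequently, there is a $p$-adic equivalence
\begin{equation}\label{eq:relative}
\K(A,m)\longrightarrow\TC(Y^1).
\end{equation}

\begin{lem}\label{lem:weight}
Let $w\ge 1$ and let $M$ be a spectrum. Then $(M\wedge\gr^wY)^{h\T}$ is a retract of $\Sigma(M\wedge\gr^wY)^{hC_w}$, and $(M\wedge\gr^wY)^{t\T}$ is a retract of $\Sigma(M\wedge\gr^wY)^{tC_w}$. Both retractions are natural in $M$.
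\end{lem}

\begin{proof}
The grading defines a coaction $\gr A\to\gr A\wedge\Sph[\Z]$, which sends the weight $w$ part to the summand indexed by $w\in\Z$. It is a map of bigraded $E_1$ ring spectra, if we place the source on the diagonal. The augmentation $\Sph[\Z]\to\Sph$ provides a left inverse. The weight $w$ part of $\THH(\Sph[\Z])$ is the suspension spectrum of the space of loops of degree $w$ in the circle, and this space is equivalent to $\T/C_w$. Applying $\THH$, we therefore obtain $\T$-equivariant maps
\[ \gr^wY\longrightarrow\gr^wY\wedge(\T/C_w)_+\longrightarrow\gr^wY \]
whose composite is the identity. Now use the natural Wirthm\"uller equivalences $(Z\wedge(\T/C_w)_+)^{h\T}\simeq\Sigma Z^{hC_w}$ and $(Z\wedge(\T/C_w)_+)^{t\T}\simeq\Sigma Z^{tC_w}$.
\end{proof}

\subsection{The periodic stable range}
We allow general coefficients, since we will use the argument again in Section \ref{sec:finite}.

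\begin{prop}\label{prop:range}
Let $E$ be a $p$-local $E_1$ ring spectrum, let $f\in\pi_\delta E$ with $\delta\ge1$, and let $M$ be a connective left $E$-module annihilated by a power of $p$. Suppose that there is an integer $\rho\ge1$ such that
\[ f^{\rho q^h}=0\quad\text{in}\quad\pi_*(E\wedge\THH(R))^{hC_q} \]
for every power $q\ge1$ of $p$. Then every class in $M_d\K(A,m)$ is $f$-torsion for
\begin{equation}\label{eq:range}
d\le\frac m4\Bigl(\frac{m}{12\rho\delta}\Bigr)^{1/n}.
\end{equation}
\end{prop}

\begin{proof}
Let $w\ge1$. Restriction from $C_w$ to its Sylow $p$-subgroup is injective on $p$-local homotopy fixed points, so $f^{\rho w_p^h}=0$ in $\pi_*(E\wedge\THH(R))^{hC_w}$. Both $(M\wedge\gr^wY)^{hC_w}$ and $(M\wedge\gr^wY)^{tC_w}$ are modules over this ring spectrum. By Lemma \ref{lem:weight} and \eqref{eq:NS}, the groups $M_*\TC(\gr^wY)$ are annihilated by $f^{2\rho w_p^h}$.

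For any integer $s\ge1$ we have
\[ \sum_{w=1}^{s-1}w_p^h\;\le\;\sum_{p^i<s}\frac{s}{p^i}\,p^{ih}\;=\;s\sum_{p^i<s}p^{in}\;\le\;2s^h. \]
Hence $f^{4\rho s^h}$ annihilates $M_*\TC(Y^1/Y^s)$. If $x\in M_d\TC(Y^1)$, then $f^{4\rho s^h}x$ lifts to $M_*\TC(Y^s)$. Since $M\wedge\TC(Y^s)$ is $(sm-1)$-connective, we conclude that $f^{4\rho s^h}x=0$ whenever
\begin{equation}\label{eq:inequality}
d+4\rho\delta s^h\le sm-2.
\end{equation}

Now let $s$ be the integer part of $(m/(12\rho\delta))^{1/n}$, and assume \eqref{eq:range}. If $s=0$, then $d<m$, and $M_d\K(A,m)=0$ by Waldhausen's estimate \cite{Wal}. If $s\ge1$, then $2s\ge(m/(12\rho\delta))^{1/n}$, so that $d\le sm/2$. We also have $4\rho\delta s^h\le sm/3$, and $2\le sm/6$ because $m\ge12$. Adding these three inequalities gives \eqref{eq:inequality}. The result now follows from \eqref{eq:relative}.
\end{proof}

\begin{thm}\label{thm:range}
Let $R$ be a connective $E_2$ ring spectrum such that $v^r=0$ in $k(h)_*R$, where $r\ge 1$, and let $A$ be a connective $E_1$ $R$-algebra. Then every class in $k(h)_d\K(A,m)$ is $v$-torsion for
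\[ d\le\frac{m^{1+1/n}}{192\,p^2\,r^{1/n}}. \]
\end{thm}

\begin{proof}
By Lemma \ref{lem:finitegroups}, we may apply Proposition \ref{prop:range} with $E=M=k(h)$, $f=v$, $\delta=2p^h-2$ and $\rho=2r$. We have $(12\rho\delta)^{1/n}\le(48rp^{n+1})^{1/n}\le48p^2r^{1/n}$.
\end{proof}

\section{Algebraic K-theory of truncated ring spectra}

In this section we prove the vanishing theorem and deduce the main result. We begin with an estimate for power operations, which is where the difference between $v_0,\dots,v_{n-1}$ and $v_n$ enters.

\subsection{Cyclic power operations}
Let $r$ be a power of $p$. For an $\MU$-module $W$, let $N_r(W)$ be the $r$-fold smash power of $W$ over $\MU$, with its action of $C_r$. The action on $N_r(\MU)=\MU$ is trivial. The Thom isomorphism for multiples of the complex regular representation identifies $N_r(\Sigma^{2d}\MU)$ with $\Sigma^{2dr}\MU$. Applying $N_r$ to cohomology classes gives the Steenrod--tom Dieck operations
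\[ P_r\colon\MU^{2d}(Z)\longrightarrow\MU^{2dr}(Z\times BC_r). \]
We use the following standard properties (see \cite[\S\S2--4]{Qui}).
\begin{enumerate}
\item The operation $P_r$ is natural and multiplicative, and its restriction to the trivial group is the $r$-th power.
\item It is additive modulo transfers from proper subgroups.
\item If $z$ is the Euler class of a line bundle, then $P_r(z)=\prod_{c=0}^{r-1}(z+_{\MU}[c](t))$.
\item If $r\ge p$, then the transfer of $1$ from $C_{r/p}$ to $C_r$ is $[r](t)/[r/p](t)$.
\end{enumerate}
We use the same notation $P_r(v_i)$ for the image of this class in $\pi_*k(h)^{hC_r}$.

\begin{lem}\label{lem:power}
For $0\le i\le n-1$, the class $P_r(v_i)\in\pi_*k(h)^{hC_r}$ is divisible by $t^e$ for some integer $e>r^h/4$.
\end{lem}

\begin{proof}
If $r=1$, then the class is zero. Assume that $r\ge p$, and put $e_0=r^h-(r/p)^h$. Let $Z=\mathbb{C}P^{p^{n-1}}$, and let $z$ be the Euler class of the tautological line bundle $L$. Restriction from $Z\times BC_r$ to $Z\times BC_{r/p}$ is surjective in $\MU$-cohomology, so the transfer ideal is generated by the class in (4). By \eqref{eq:wseries}, its image in $k(h)$-cohomology is divisible by $t^{e_0}$. Thus $P_r$ induces a ring homomorphism
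\[ \theta\colon\MU^{*}(Z)\longrightarrow\F_p[v][t,z]/(t^{e_0},z^{p^{n-1}+1}). \]
By (3) and \eqref{eq:wseries}, we have $\theta(z)\equiv\chi z$ mod $z^2$, where
\[ \chi=\prod_{c=1}^{r-1}[c](t)\doteq v^\alpha t^\beta \]
for some $\alpha\ge0$ and
\[ \beta=\sum_{c=1}^{r-1}c_p^h=\sum_{p^j<r}\frac{r}{p^j}\cdot\frac{p-1}{p}\cdot p^{jh}=\frac{r(p-1)}{p}\cdot\frac{r^n-1}{p^n-1}. \]
Put $e_i=e_0-(p+\dots+p^i)\beta$ for $1\le i\le n-1$. Since $p+\dots+p^{n-1}<(p^n-1)/(p-1)$, we have
\[ e_i>r^h\Bigl(1-\frac1{p^h}-\frac1p\Bigr)\ge\frac{r^h}4\qquad\text{for }0\le i\le n-1. \]
It therefore suffices to show that $\theta(v_i)$ is divisible by $t^{e_i}$.

Write $[p](z)=\sum_jb_jz^j$ in $\MU^*(Z)$. This is the Euler class of $L^{\otimes p}$, so $P_r([p](z))$ is divisible by $[p](z)$ by (3). In $k(h)^*(Z)$ we have $[p](z)=vz^{p^h}=0$. Hence
\begin{equation}\label{eq:theta}
\sum_j\theta(b_j)\,\theta(z)^j=0.
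\end{equation}
We now argue by induction on $i$, starting from $\theta(v_0)=p=0$. Let $1\le i\le n-1$. For $j<p^i$ we have $b_j\in I_i$, so $\theta(b_j)\equiv0$ mod $t^{e_{i-1}}$ by the induction hypothesis. The coefficient of $z^{p^i}$ in \eqref{eq:theta} then gives
\[ \theta(v_i)\,\chi^{p^i}=0\quad\text{in}\quad\F_p[v][t]/(t^{e_{i-1}}). \]
Since $v$ is not a zero divisor in this ring, $\theta(v_i)$ is divisible by $t^{e_{i-1}-p^i\beta}=t^{e_i}$.
\end{proof}

\begin{cor}\label{cor:products}
Let $m\ge 1$, and let $q$ be a power of $p$ with $q^n\ge4p^{2n+1}m$. Let $r$ divide $q$, and let $\gamma\in\pi_*k(h)^{hC_r}$ be a product of $q/r$ classes of the form $P_r(v_i)$ with $0\le i\le n-1$. Then $\gamma$ is divisible by $v^{qm+1}$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:power}, the class $\gamma$ is represented by a homogeneous power series whose monomials $v^at^e$ all satisfy $e>(q/r)r^h/4$. The degree of $\gamma$ is nonnegative, so they also satisfy $a\ge e/(p^h-1)$. If $q/r\ge4$, then each of these monomials is a multiple of $[r](t)$ by \eqref{eq:wseries}, and $\gamma=0$. Otherwise $r\ge q/p$, and
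\[ a>\frac{qr^n}{4p^h}\ge\frac{q\cdot q^n}{4p^{2n+1}}\ge qm. \qedhere \]
\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{thm:vanishing}
Let $R$ be a connective $E_2$ ring spectrum with $v_h^m\in I_n\MU_*R$, where $m\ge1$. Then $k(h)_*\TC(R)$ is annihilated by $v^N$ for some $N\le8p^4m^{1+1/n}$, and
\[ \ord_h(R)\le8p^4m^{1+1/n}+\ord_h(\Z). \]
\end{thm}

\begin{proof}
Let $q$ be the least power of $p$ with $q^n\ge4p^{2n+1}m$. Then
\[ q<p\,(4p^{2n+1}m)^{1/n}\le4p^4m^{1/n}. \]
Let $X=k(h)\wedge\THH(R)$. We first show that $v^{qm}=0$ in $\pi_*X^{hC_q}$.

Let $W=\bigvee_{i=0}^{n-1}\Sigma^{|v_i|}\MU$, and let $g\colon W\to\MU$ be the map with components $v_0,\dots,v_{n-1}$. The hypothesis says that the $\MU$-module map representing $v_h^m\in\MU_*R$ factors as
\[ \Sigma^{m|v_h|}\MU\longrightarrow W\wedge R\xrightarrow{\ g\wedge R\ }\MU\wedge R. \]
Apply $N_q$ to this factorization. The inclusion of the $0$-simplices in the $q$-fold edgewise subdivision of the cyclic bar construction is a $C_q$-equivariant map $R^{\wedge q}\to\THH(R)$. It is natural in $R$, and so is equivariantly compatible with the unit maps from $\Sph$. Composing with it and with $\MU\to k(h)$, we find that $P_q(v_h)^m\in\pi_*X^{hC_q}$ lies in the image of
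\begin{equation}\label{eq:norm}
\pi_*\bigl(N_q(W)\wedge_{\MU}X\bigr)^{hC_q}\xrightarrow{\ N_q(g)\ }\pi_*X^{hC_q}.
\end{equation}

The module $N_q(W)$ is a wedge indexed by the functions $\sigma\colon C_q\to\{0,\dots,n-1\}$, and $C_q$ permutes the summands. Suppose that $\sigma$ has stabilizer $C_r$. The wedge over the orbit of $\sigma$ is induced up from an even suspension of $\MU$ with trivial $C_r$-action. On this wedge, $N_q(g)$ is adjoint to the class
\[ \gamma_\sigma=\prod_{c\in C_q/C_r}P_r(v_{\sigma(c)}). \]
Thus the image of \eqref{eq:norm} is the sum of the subgroups $\tr_{C_r}^{C_q}(\gamma_\sigma\cdot\pi_*X^{hC_r})$. Transfers are linear over $\MU_*$. By Corollary \ref{cor:products}, it follows that $P_q(v_h)^m$ is divisible by $v^{qm+1}$ in $\pi_*X^{hC_q}$.

On the other hand, $P_q(v_h)\equiv v^q$ mod $t$ in $\pi_*k(h)^{hC_q}$. Any other monomial of the same degree as $v^q$ is divisible by $v^{q+1}$. Therefore $P_q(v_h)^m\equiv v^{qm}$ mod $v^{qm+1}$. We conclude that $v^{qm}$ is divisible by $v^{qm+1}$ in $\pi_*X^{hC_q}$, so it vanishes there by Lemma \ref{lem:nakayama}.

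By \eqref{eq:gysin}, the class $v^{qm}$ is now divisible by $[q](t)=v^{a(q)}t^{q^h}$ in $\pi_*X^{h\T}$. Since $a(q)\ge(q/p)^h>qm$, Lemma \ref{lem:nakayama} applies again and shows that $v^{qm}=0$ in $\pi_*X^{h\T}$. Hence $v^{qm}$ annihilates both $\pi_*X^{h\T}$ and $\pi_*X^{t\T}$. By \eqref{eq:NS}, the first assertion holds with $N=2qm$.

Finally, the fiber of $\K(R)\to\TC(R)$ is $p$-adically equivalent to the fiber of $\K(\pi_0R)\to\TC(\pi_0R)$, which is a $\K(\Z)$-module. Its $k(h)$-homology is therefore annihilated by $v^{\ord_h(\Z)}$. This proves the second assertion.
\end{proof}

\begin{cor}\label{cor:truncated}
Let $A$ be a connective $E_1$ ring spectrum with $\pi_iA=0$ for $i\ge m$. Then $k(h)_*\K(A)$ is annihilated by $v^N$ for some $N\le8p^4m^{1+1/n}+\ord_h(\Z)$.
\end{cor}

\begin{proof}
Truncation of connective spectra is lax symmetric monoidal, so $A$ is an algebra over $R=\tau_{<m}\Sph$ and $\K(A)$ is a $\K(R)$-module. It suffices to check the hypothesis of Theorem \ref{thm:vanishing} for $R$. The Postnikov tower of $R$ filters the $\MU$-module $\MU/p\wedge R$ with $m$ layers, each of which is a module over $\MU\wedge H\F_p$. The formal group law of $\MU\wedge H\F_p$ is isomorphic to the additive one, so $v_h$ acts by zero on each layer. Hence $v_h^m$ annihilates $\pi_*(\MU/p\wedge R)$, and $v_h^m\in p\,\MU_*R$.
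\end{proof}

\subsection{The rate of redshift}
We now put the two estimates together.

\begin{thm}\label{thm:rate}
Let $R$ be a connective $E_\infty$ ring spectrum with $K(n)_*R\ne0$, or an $E_3$ form of $\BPn$. Then for all $m\ge1$
\[ \frac{m^{1+1/n}}{384\,p^{n+3}}\;<\;\ord_{n+1}(\tau_{<m}R)\;\le\;8p^4\,m^{1+1/n}+\ord_{n+1}(\Z). \]
\end{thm}

\begin{proof}
The upper bound is Corollary \ref{cor:truncated}. For the lower bound, we choose a ring map $R\to R'$ to a connective $E_2$ ring spectrum such that $v=0$ in $k(h)_*R'$ and $K(h)_*\K(R')\ne0$.

If $R$ is $E_\infty$, then $L_{T(n)}R\neq0$. By \cite[Theorem D]{BSY}, any nonzero $T(n)$-local $E_\infty$ ring spectrum has an $E_\infty$ map to a Lubin--Tate theory $\mathcal{E}$ of height $n$. We take $R'=\tau_{\ge0}\mathcal{E}$. By \cite{Yuan} we have $L_{T(h)}\K(\mathcal{E})\ne0$, and hence $L_{T(h)}\K(R')\ne0$. If $R=\Bn$, we take $R'=R$. Here $L_{T(h)}\K(R')\ne0$ by \cite{HW,AK}; see Theorem \ref{thm:AK}. In both cases $K(h)_*\K(R')\ne0$, because a $K(h)$-acyclic ring spectrum is $T(h)$-acyclic by the nilpotence theorem \cite{HS}. In both cases $v=0$ in $k(h)_*R'$, by Lemma \ref{lem:oriented} and Examples \ref{exs}.

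Let $N=\ord_h(\tau_{<m}R)$. The class $v^N\in k(h)_*\K(R')$ maps to zero in $k(h)_*\K(\tau_{<m}R')$, so it lifts to $k(h)_*\K(R',m)$. It is not $v$-torsion, and so neither is its lift. Theorem \ref{thm:range} with $r=1$ gives
\[ (2p^{n+1}-2)N>\frac{m^{1+1/n}}{192\,p^2}, \]
which implies the lower bound.
\end{proof}

\begin{rem}
The theorem shows that the exponent $1+1/n$ cannot be improved in either Theorem \ref{thm:range} or Theorem \ref{thm:vanishing}. The hypothesis on an $E_\infty$ ring spectrum $R$ is also necessary. If $K(n)_*R=0$, then $K(n+1)_*R=0$ by \cite{Hahn}, and so $\K(R)$ is $K(n+1)$-acyclic by \cite{LMMT,CMNN}. In that case $\ord_{n+1}(\tau_{<m}R)$ is bounded by the finite number $\ord_{n+1}(R)$. Thus no rate of growth between bounded and $m^{1+1/n}$ occurs.
\end{rem}

\section{Truncations of $\Bn$ with finite coefficients}\label{sec:finite}

In this section $\Bn$ is an $E_3$ form of $\BPn$, for example $\ell$ when $n=1$. We fix a finite $p$-local spectrum $F$ of type $h$, which we may assume is connective, and a $v_h$ self-map $f\colon\Sigma^\delta F\to F$ \cite{HS}. We regard $f$ as an element of $\pi_\delta E$, where $E=F\wedge DF$ is the endomorphism ring spectrum of $F$. Our goal is to replace $k(h)$ by $F$ in the results above.

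\subsection{Descent from Morava K-theory}
The orientation of $\Bn$ lifts to an $E_2$ map by \cite[Theorem 1.2]{CM}, so $\Bn$ is an $E_1$ $\MU$-algebra form of $\BPn$. The following theorem therefore applies. Its first two parts are due to Hahn--Wilson \cite{HW} for $E_3$ $\MU$-algebra forms.

\begin{thm}[{\cite[Theorem A]{AK}}]\label{thm:AK}
The spectrum $\K(\Bn)$ is not $T(h)$-acyclic. The map $\K(\Bn)_{(p)}\to L_h^f\K(\Bn)$ has bounded above fiber. The map $L_h^f\K(\Bn)\to L_h\K(\Bn)$ is an equivalence.
\end{thm}

Let $J$ be the fiber of the unit map $\Sph\to k(h)$. Say that a spectrum $Z$ is $k(h)$-nilpotent if the map $J^{\wedge s}\wedge Z\to Z$ is null for some $s$. Such spectra form a thick subcategory that contains all $k(h)$-modules.

\begin{lem}\label{lem:nilpotent}
The spectrum $E\wedge\K(\Bn)$ is $k(h)$-nilpotent.
\end{lem}

\begin{proof}
In this proof we consider only spectra annihilated by a power of $p$. If such a spectrum has finitely many nonzero homotopy groups, then it is a finite extension of $H\F_p$-modules, so it is $k(h)$-nilpotent. The functor $\tau_{\ge0}$ is exact up to spectra of this kind. Hence the spectra $Z$ for which $\tau_{\ge0}Z$ is $k(h)$-nilpotent form a thick subcategory. It contains all $K(h)$-modules.

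Since $E$ is finite of type $h$, the spectrum $L_hE$ lies in the thick subcategory generated by $K(h)$-modules \cite[\S8]{HoS}. The same is then true of $E\wedge L_h\K(\Bn)\simeq L_hE\wedge\K(\Bn)$, so the connective cover of this spectrum is $k(h)$-nilpotent. By Theorem \ref{thm:AK}, this connective cover agrees with the bounded below spectrum $E\wedge\K(\Bn)$ after applying $\tau_{\ge j}$ for large $j$. The claim follows.
\end{proof}

\begin{lem}\label{lem:descent}
There is an integer $\lambda\ge1$ with the following property. Let $G$ be a finite group, and let $Y$ be an $E_1$ ring spectrum with $G$-action that receives an equivariant ring map from $\K(\Bn)$ with the trivial action. If $N\ge1$ and $v^N=0$ in $\pi_*(k(h)\wedge Y)^{hG}$, then $f^{\lambda N}=0$ in $\pi_*(E\wedge Y)^{hG}$.
\end{lem}

\begin{proof}
The $\F_p[v]$-module $k(h)_*E$ is finitely generated, so the image of some power $f^a$ is divisible by $v$. Since $v$ is central, $f^{aN}$ maps to zero in $\pi_*(k(h)\wedge E\wedge Y)^{hG}$. It therefore lifts to $\pi_*(J\wedge E\wedge Y)^{hG}$. Using the multiplication of $E\wedge Y$, we see that $f^{asN}$ lifts to $\pi_*(J^{\wedge s}\wedge E\wedge Y)^{hG}$ for all $s\ge 1$.

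By Lemma \ref{lem:nilpotent}, we can choose $s\ge 1$ so that $J^{\wedge s}\wedge E\wedge\K(\Bn)\to E\wedge\K(\Bn)$ is null. The spectrum $E\wedge Y$ is an equivariant retract of $E\wedge\K(\Bn)\wedge Y$. Hence $J^{\wedge s}\wedge E\wedge Y\to E\wedge Y$ is equivariantly null, and we may take $\lambda=as$.
\end{proof}

\subsection{The threshold}

\begin{thm}\label{thm:threshold}
There are constants $c,C>0$, depending only on $\Bn$, $F$ and $f$, such that the following hold for all large $m$.
\begin{enumerate}
\item For every connective $E_1$ $\Bn$-algebra $A$, all classes in $F_d\K(A,m)$ are $f$-torsion for $d\le cm^{1+1/n}$.
\item Let $\Bn\to R$ be a map of connective $E_2$ ring spectra. Suppose that either $\pi_iR=0$ for $i\ge m$, or $v_n^m=0$ in $\pi_*R$. Then $f^N$ is null on $F\wedge\K(R)$ for some $N\le Cm^{1+1/n}$.
\item The map $F_d\K(\Bn)\to F_d\K(\tau_{<m}\Bn)$ is injective for $d\le cm^{1+1/n}$ and zero for $d\ge Cm^{1+1/n}$.
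\end{enumerate}
\end{thm}

\begin{proof}
The trace is a $\T$-equivariant ring map $\K(\Bn)\to\THH(\Bn)$. By Lemmas \ref{lem:oriented}, \ref{lem:finitegroups} and \ref{lem:descent}, we have $f^{2\lambda q^h}=0$ in $\pi_*(E\wedge\THH(\Bn))^{hC_q}$ for every power $q$ of $p$. Part (1) follows from Proposition \ref{prop:range} with $M=F$ and $\rho=2\lambda$.

In part (2), we have $\ord_h(R)\le8p^4m^{1+1/n}+\ord_h(\Z)$. In the first case this is Corollary \ref{cor:truncated}. In the second case it follows from Lemma \ref{lem:oriented} and Theorem \ref{thm:vanishing}. Now apply Lemma \ref{lem:descent} to $Y=\K(R)$ and the trivial group.

For part (3), note that the cofiber of $f$ has type $h+1$, so it is annihilated by $L_h^f$. By Theorem \ref{thm:AK}, there is an integer $d_0$ such that
\[ f\colon F_d\K(\Bn)\longrightarrow F_{d+\delta}\K(\Bn) \]
is bijective for $d\ge d_0$. In particular, there is no nonzero $f$-torsion in degrees $d\ge d_0$. By part (1), the map in part (3) is therefore injective for $d_0\le d\le cm^{1+1/n}$. If $m\ge d_0$, then it is also injective for $d<d_0$, because $F\wedge\K(\Bn,m)$ is $(m+1)$-connective.

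Finally, let $N$ be as in part (2) for $R=\tau_{<m}\Bn$. Every class in $F_d\K(\Bn)$ with $d\ge d_0+N\delta$ is divisible by $f^N$, and so maps to zero. After enlarging $C$, this completes the proof.
\end{proof}

\begin{rem}
The bound in part (2) is also optimal for quotients by $v_n^m$. Let $R$ be obtained from $\Bn$ by attaching an $E_2$ cell along $v_n^m$. Then $\Bn\to\tau_{<m|v_n|}\Bn$ factors through $R$. By Theorem \ref{thm:AK}, there is a class $x\in F_*\K(\Bn)$ that is not $f$-torsion. By part (3), for large $m$ the image of $f^Nx$ in $F_*\K(R)$ is nonzero as long as $N\delta+|x|\le c(m|v_n|)^{1+1/n}$. So the order of nilpotence of $f$ on $F\wedge\K(R)$ is $m^{1+1/n}$ up to constants, whereas for $\Z/p^m$ the order of $v_1$ is exponential in $m$ \cite{AKN}.
\end{rem}

We end with the case that our methods leave open.

\begin{question}\label{question}
Is the order of nilpotence of $f$ on $F\wedge\K(\tau_{<m}\Sph)$ at most a constant multiple of $m^{1+1/n}$?
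\end{question}

\begin{rem}
A positive answer would extend Theorem \ref{thm:threshold}(2) to all truncated connective ring spectra. The proof of Lemma \ref{lem:descent} rests on the telescope conjecture for $\K(\Bn)$. That conjecture fails for the sphere spectrum at all heights $h\ge2$ by \cite{BHLS}, and hence for $\K(\Sph)$, so a different argument would be needed.
\end{rem}

\end{document}
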